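\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}\,}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\SL}{{\mathrm{SL}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Delocalization for Infinite-Range Block Factors]{Delocalization for Random Schr\"odinger Operators Defined by Infinite-Range Block Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct discrete one-dimensional Schr\"odinger operators whose potentials are bounded factors of an i.i.d.\ sequence, are approximated by block factors at an arbitrarily fast exponential rate, and nevertheless produce an interval of purely absolutely continuous spectrum. The rest of the spectrum is Anderson localized. The rate is proportional to the logarithm of the size of the potential, and this order is optimal. The same construction gives absolutely continuous spectrum for potentials isomorphic to any prescribed aperiodic ergodic system, and for H\"older sampling functions on any subshift without a fixed point. The proof cancels the backscattering in a whole band by tuning two parameters per cell.
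\end{abstract}

\maketitle

\section{Introduction}

A guiding principle in the theory of random Schr\"odinger operators says that in one dimension any amount of disorder localizes all states. The operators in question act on $\ell^2(\Z)$ by
\begin{equation}\label{e.H}
[Hu](n)=u(n+1)+u(n-1)+v_nu(n).
\end{equation}
If the $v_n$ are bounded, non-constant and i.i.d., the principle is a theorem: almost surely, $H$ has pure point spectrum with exponentially decaying eigenfunctions. See \cite{KuS} for regular distributions, \cite{CKM} for general ones, and \cite{DF} for a textbook account.

How much independence does the principle need? Damanik, Gorodetski and Kleptsyn \cite{DGK} proved localization for every bounded non-constant block factor $v_n=g(\xi_n,\dots,\xi_{n+k-1})$ of an i.i.d.\ sequence. The Lyapunov exponent of such a model may vanish, as it does for random dimers \cite{DWP}, but only at finitely many energies. In \cite[Remark~1.3(g)]{DGK} they suggest that the range of $g$ need not be finite, provided that the dependence on distant variables decays fast enough in a suitable sense.

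Earlier results support this. Kotani theory \cite{K1,S1} excludes absolutely continuous spectrum for non-deterministic potentials, and hence for codes that look in one direction only \cite{DK}. Potentials sampled along hyperbolic dynamics were studied at small coupling in \cite{CS,BS}. Avila, Damanik and Zhang showed that, over a subshift of finite type with a fixed point, the Lyapunov exponent of a non-constant H\"older sampling function vanishes only on a discrete set \cite{ADZ1}. They proved localization if the function is small or locally constant \cite{ADZ2}. See \cite{PWP,Ch} for recent work on special classes. In the physics literature, bands of extended states are sought among potentials with slowly decaying correlations \cite{IK}.

On the other side, absolutely continuous spectrum has long been tied to almost periodicity. The Kotani--Last conjecture asserted that an ergodic potential with such spectrum must be almost periodic. It was disproved by Avila \cite{A} and, for Jacobi matrices, by Volberg and Yuditskii \cite{VY}; see also \cite{DY,YZ}. To our knowledge, none of these examples is known to be mixing or to have positive entropy.

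Here we show that the principle fails for codes of infinite range, even with very fast decay. Let $\xi=\{\xi_n\}_{n\in\Z}$ be i.i.d., let $T$ be the left shift, and let $g$ be a bounded measurable function of $\xi$. We say that $g$ has \emph{rate} $K>0$ if there are a constant $C$ and block codes $g_r=g_r(\xi_{-r},\dots,\xi_r)$ with
\[
\E|g-g_r|\le Ce^{-Kr},\qquad r\ge1.
\]
The potential $v_n=g(T^n\xi)$ is then stationary and mixing, and its correlations decay exponentially.

\begin{theorem}\label{t.main}
Let the $\xi_n$ be uniformly distributed on $[0,1]$. For every sufficiently large $\Lambda$ there are a Borel function $g$ of rate $K=\frac1{20}\log\Lambda$, with $|g|\le\Lambda$, and a non-degenerate compact interval $I$, such that the operator \eqref{e.H} with $v_n=g(T^n\xi)$ almost surely has the following properties.
\begin{enumerate}[\rm(i)]
\item The interval $I$ is a connected component of $\sigma(H)$, and the spectrum is purely absolutely continuous on $I$. For $E$ in the interior of $I$, all solutions of $Hu=Eu$ are bounded.
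\item The rest of the spectrum is non-empty and pure point, with exponentially decaying eigenfunctions.
\end{enumerate}
Moreover, one can arrange that $|g-g_r|\le Ce^{-Kr}$ outside an event of probability at most $Ce^{-cr\log r}$, where $c>0$.
\end{theorem}

Thus no exponential rate guarantees localization. By the Guarneri--Combes--Last bound \cite{L}, states with a component in the band $I$ spread ballistically in the time-averaged sense. In contrast with \cite{DGK}, removing neighborhoods of finitely many energies therefore cannot restore dynamical localization, unless they cover the band.

The relation between $K$ and $\Lambda$ is optimal up to a constant factor:

\begin{theorem}\label{t.fast}
Let $\xi$ be any i.i.d.\ sequence, and let $g$ be essentially non-constant, with $|g|\le\Lambda$. If $g$ has rate $K>2\log(2\Lambda+4)$, then the Lyapunov exponent is positive at almost every energy, and almost surely $H$ has no absolutely continuous spectrum.
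\end{theorem}

Our construction uses very little about the source of the randomness. It shows that the presence of absolutely continuous spectrum places no restriction on the ergodic-theoretic type of an aperiodic potential:

\begin{theorem}\label{t.all}
Consider potentials of the form $v_n=f(T^n\omega)$, $\omega\in\Omega$.
\begin{enumerate}[\rm(a)]
\item Let $T$ be an invertible ergodic transformation of a non-atomic standard probability space $\Omega$. There is a bounded measurable $f$ such that $\omega\mapsto v$ is injective off a null set, and {\rm(i)} holds almost surely for a fixed interval $I$.
\item Let $(\Omega,T)$ be a subshift over a finite alphabet with no fixed point, and let $K>0$. There is a non-constant $f$ such that $|f(\omega)-f(\tilde\omega)|\le Ce^{-Kr}$ whenever $\omega$ and $\tilde\omega$ agree on $[-r,r]$, and {\rm(i)} holds for every $\omega$ for a fixed interval $I$.
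\end{enumerate}
\end{theorem}

Together with \cite[Theorem~1.1]{ADZ1}, part (b) gives an exact criterion. Consider a subshift of finite type with a fully supported ergodic measure that has a local product structure. Then some non-constant H\"older function produces absolutely continuous spectrum if and only if the subshift has no fixed point. This includes mixing subshifts.

The construction has two steps. First we cut $\Z$ into cells, each consisting of a well followed by a high barrier. At small energies the barriers can be eliminated. What remains is a recurrence on the wells that is close to the free one, $U_{m+1}+U_{m-1}=(\lambda+\lambda^{-1})U_m$. In the second step we look for a solution whose ratios $U_{m+1}/U_m$ are close to $\lambda$ and holomorphic in $\lambda$ \emph{across} the unit circle. The positive Laurent modes of these ratios are determined from the left, and the negative ones from the right. The two recursions are compatible if two real conditions hold in each cell. We meet these conditions by slightly adjusting the depth of the well and one value in the barrier. All other parameters remain free, and we take them to be random.

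\begin{remark}\

\begin{enumerate}[a)]
\item One may think of our potentials as a gas of solitons \cite{Z} that is transparent in the band $I$. Reflectionless operators with additional spectrum are classical \cite{Ma,K3,HMR}. The issues here are to keep the off-diagonal entries equal to $1$, and to obtain local dependence on freely prescribed data. Absorbing obstructions into extra parameters is Moser's method of modifying terms \cite{Mo}.
\item The exceptional event in Theorem~\ref{t.main} should not be expected to be removable. For a finite alphabet, a uniform exponential bound means that $g$ is H\"older on the full shift, which has a fixed point, so \cite{ADZ1} applies.
\item By Kotani theory our potentials are deterministic: the past determines the future. This is compatible with mixing because the code looks in both directions.
\item The band is narrow, but it carries at least a fifth of the density of states; see \eqref{e.density}. Coexistence of absolutely continuous and point spectrum was known for quasi-periodic potentials \cite{B,BK}.
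\item In our examples gaps separate $I$ from the localized spectrum, and the spectrum as a whole is not absolutely continuous, unlike in \cite{A,VY}. We do not determine the best constant in the threshold $K\asymp\log\Lambda$, and Theorem~\ref{t.fast} does not assert localization.
\end{enumerate}
\end{remark}

\section{Tools from Spectral Theory}\label{s.tools}

We collect the known results that will be used. All potentials are real and bounded. For a solution of $Hu=Eu$ put $\vec u(n)=(u(n+1),u(n))^\top$, so that
\[
\vec u(n)=\Pi_{n,E}\,\vec u(n-1),\qquad \Pi_{n,E}=\begin{pmatrix}E-v_n&-1\\1&0\end{pmatrix}.
\]
Let $A_{n,E}$, $n\in\Z$, be the matrix that takes $\vec u(0)$ to $\vec u(n)$. Let $\mu_n$ be the spectral measure of $\delta_n$. The Wronskian $W(u,\tilde u)=u(n+1)\tilde u(n)-u(n)\tilde u(n+1)$ of two solutions does not depend on $n$. For non-real $E$, let $u_\pm$ be the solutions that are square summable at $\pm\infty$, and put $m_\pm=u_\pm(1)/u_\pm(0)$. Then
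\begin{equation}\label{e.green}
\int\frac{d\mu_n(x)}{x-E}=\frac{u_+(n)u_-(n)}{W(u_+,u_-)}.
\end{equation}
We call $H$ \emph{reflectionless} on $Z\subset\R$ if, for almost every $E\in Z$, the non-tangential limits $m_\pm(E+i0)$ are non-real and complex conjugate to each other. A \emph{right limit} of $v$ is a pointwise limit of translates $v_{\cdot+n_j}$ with $n_j\to+\infty$.

\begin{theorem}[\cite{K1,S1,LS}; see also \cite{DF}]\label{t.kotani}
Let $v$ be stationary and ergodic, let $L(E)=\lim_{n\to\infty}\frac1n\E\log\|A_{n,E}\|$, and let $\mZ=\{E\in\R: L(E)=0\}$. Almost surely:
\begin{enumerate}[\rm(a)]
\item $\sigma(H)$ has no isolated points, and there is no absolutely continuous spectrum if $\mZ$ is a null set;
\item $H$ is reflectionless on $\mZ$;
\item $\mZ\setminus\sigma(\tilde H)$ is a null set whenever the potential of $\tilde H$ is a right limit of $v$.
\end{enumerate}
\end{theorem}

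\begin{theorem}[Shnol; see \cite{DF}]\label{t.shnol}
The measures $\mu_n$ are carried by the set of $E$ for which $Hu=Eu$ has a non-zero polynomially bounded solution.
\end{theorem}

\begin{theorem}[\cite{SY}; see also \cite{Te}]\label{t.gap}
If $\sigma(H)$ is a finite union of non-degenerate compact intervals and $H$ is reflectionless on $\sigma(H)$, then $v$ is almost periodic.
\end{theorem}

\begin{theorem}[{\cite[Proposition~1.3 and Theorem~4.1]{Ru}}]\label{t.ruelle}
Let $\{M_n\}_{n\ge1}$ be a bounded sequence in $\SL(2,\R)$ with $\frac1n\log\|M_n\cdots M_1\|\to L>0$.
\begin{enumerate}[\rm(a)]
\item Under $M_n\cdots M_1$, the vectors of one line decay at the exponential rate $L$, and all other vectors grow at the rate $L$.
\item If $M_n'\in\SL(2,\R)$ and $\|M_n'-M_n\|\le Ce^{-cn}$ with $c>0$, then also $\frac1n\log\|M'_n\cdots M'_1\|\to L$.
\end{enumerate}
\end{theorem}

In \cite{Ru} the perturbation in (b) is assumed to be small in a weighted norm. This can be arranged by decreasing $c$ and changing finitely many $M'_n$, which does not affect the limit. The last tool is a form of the Birman--Solomyak formula \cite{BiS,S2}.

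\begin{lemma}\label{l.average}
Let $v^\tau$, $0\le\tau\le\tau_0$, be potentials with $|v_n^\tau-v_n^{\tau'}|\le c_n|\tau-\tau'|$ and $\sum_nc_n<\infty$. For every Borel set $S$ of Lebesgue measure zero,
\[
\int_0^{\tau_0}\sum_n\dot v_n^\tau\,\mu_n^\tau(S)\,d\tau=0,
\]
where the dot denotes $d/d\tau$.
\end{lemma}

\begin{proof}
For a polynomial $P$, the function $\tau\mapsto\tr(P(H^\tau)-P(H^0))$ is Lipschitz, with derivative $\sum_n\dot v_n^\tau\int P'\,d\mu_n^\tau$ almost everywhere. By Krein's trace formula, its value at $\tau_0$ is $\int P'(E)\,\Xi(E)\,dE$, where $\Xi$ is integrable, compactly supported and independent of $P$. Hence the compactly supported signed measure $\int\sum_n\dot v^\tau_n\mu^\tau_n\,d\tau$ has density $\Xi$.
\end{proof}

\section{The Reduction to a Recurrence on the Wells}\label{s.reduction}

In Sections~\ref{s.reduction}--\ref{s.proofs}, $t$ is a parameter that exceeds a sufficiently large absolute constant, and
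\[
\eps=t^{-6},\qquad I=[-2\eps,2\eps].
\]
The constants $C$, $C_1$, $C_2$ and those in $O(\cdot)$ are absolute.

A \emph{configuration} $\gamma$ consists of integers $x_m$ and numbers $\eta_m\in[0,1]$, $m\in\Z$, such that
\[
\ell_m:=x_{m+1}-x_m\in\{2,3,4\}.
\]
We call $x_m$ the $m$-th \emph{well} and $\{x_m+1,\dots,x_{m+1}-1\}$ the $m$-th \emph{barrier}. Together they form the $m$-th \emph{cell}.

The potential on a barrier is the diagonal of the $(\ell-1)\times(\ell-1)$ matrix
\begin{equation}\label{e.V}
V=t^{6/(\ell-1)}\diag\big(e^{(\ell-2)\eta-\alpha},-e^{-\eta},\dots,-e^{-\eta}\big),
\end{equation}
where $\alpha$ will be tuned. This choice has two features. The determinant $\det V=(-1)^\ell\eps^{-1}e^{-\alpha}$ has a modulus that is independent of $\ell$ and $\eta$. Also, for $\ell\ge3$ every diagonal entry increases with $\eta$.

Let $\Delta$ be the adjacency matrix of $\{1,\dots,\ell-1\}$, put $G(E)=(V+\Delta-E)^{-1}$, and define
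\begin{gather*}
a=\eps^{-1}G(E)_{1,\ell-1},\qquad p=\big(G(E)G(0)\big)_{1,1},\qquad q=\big(G(E)G(0)\big)_{\ell-1,\ell-1},\\
p^0=G(0)_{1,1},\qquad q^0=G(0)_{\ell-1,\ell-1}.
\end{gather*}

\begin{lemma}\label{l.barrier}
{\rm(a)} For complex $|\eta|\le2$, $|\alpha|\le1$, $|E|\le1$, the matrix $G$ is holomorphic, and $a=e^{\alpha+d}$ with a holomorphic function $d$ that is real for real arguments. The quantities $G,d,p,q$ are $O(t^{-2})$. So are their first derivatives in $\eta$ and $\alpha$ when $\eta\in[0,1]$ and $|\alpha|\le\frac12$.

{\rm(b)} Let $\eta\in[0,1]$, $\alpha\in[-\frac12,\frac12]$ and $E\in[-t^2/4,t^2/4]$. Then the diagonal entries of $V$ have modulus at least $t^2/3$, the quantities $G,p,q$ are $O(t^{-2})$, and $a=O(1)$.
\end{lemma}

\begin{proof}
In (a) we have $\|V^{-1}\|\le Ct^{-2}$, so $G,p,q$ are controlled by a Neumann series. Cramer's rule gives $G(E)_{1,\ell-1}=(-1)^\ell/\det(V+\Delta-E)$. Thus $a=e^{\alpha+d}$ with $d=-\log\det(1+V^{-1}(\Delta-E))=O(t^{-2})$. The derivatives are bounded by Cauchy's estimate. In (b), each diagonal entry $\nu$ of $V$ satisfies $|\nu|\ge t^2/e$, and so $|\nu-E|\ge|\nu|/4$. The same argument applies, with the Neumann series expanded around $V-E$.
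\end{proof}

Fix a configuration and real numbers $\alpha_m\in[-\frac12,\frac12]$ and $\beta_m$. A subscript $m$ on $V,G,a,d,p,q,p^0,q^0$ means evaluation at $(\ell_m,\eta_m,\alpha_m)$. Define $v$ on the $m$-th barrier by the diagonal of $V_m$, and at the wells by
\begin{equation}\label{e.well}
v_{x_m}=p_m^0+q_{m-1}^0-\eps\beta_m.
\end{equation}

\begin{lemma}\label{l.reduce}
Let $E=-\eps z$ be as in part {\rm(a)} or {\rm(b)} of Lemma~\ref{l.barrier}, and put $s_m=p_m+q_{m-1}$. The map $u\mapsto U_m=u(x_m)$ is a bijection between the solutions of $Hu=Eu$ and the solutions of
\begin{equation}\label{e.rec}
a_mU_{m+1}+a_{m-1}U_{m-1}+\beta_mU_m=z(1+s_m)U_m.
\end{equation}
Moreover, $|u(n)|\le|U_m|+|U_{m+1}|$ on the $m$-th cell, and
\begin{equation}\label{e.wr}
W(u,\tilde u)=-\eps a_m\big(U_{m+1}\tilde U_m-U_m\tilde U_{m+1}\big).
\end{equation}
\end{lemma}

\begin{proof}
The equation $Hu=Eu$ holds on the $m$-th barrier if and only if the restriction of $u$ to that barrier equals $-G_m(E)(U_m\delta_1+U_{m+1}\delta_{\ell_m-1})$. This gives the bound on $|u(n)|$. Since $G$ is symmetric and $G(E)=G(0)+EG(E)G(0)$, it also gives
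\begin{align*}
u(x_m+1)&=-(p^0_m+Ep_m)U_m-\eps a_mU_{m+1},\\
u(x_m-1)&=-(q^0_{m-1}+Eq_{m-1})U_m-\eps a_{m-1}U_{m-1}.
\end{align*}
The first line implies \eqref{e.wr}. Insert both lines and \eqref{e.well} into the equation at $x_m$, and divide by $-\eps$. The result is \eqref{e.rec}.
\end{proof}

Let $\mA$ be the real Banach algebra of Laurent series $\varphi=\sum_j\varphi^{(j)}\lambda^j$ with real coefficients and finite norm
\[
\|\varphi\|=\sum_{j\in\Z}|\varphi^{(j)}|\,t^{|j|}.
\]
Its elements are continuous on the annulus $\mathbb A=\{t^{-1}\le|\lambda|\le t\}$, holomorphic in its interior, and bounded there by their norm. From now on we parametrize small energies by
\[
z=\lambda+\lambda^{-1},\qquad E(\lambda)=-\eps(\lambda+\lambda^{-1}),
\]
so that the unit circle is mapped onto $I$. For two configurations put
\[
\kappa_m=|\ell_m-\tilde\ell_m|+|\eta_m-\tilde\eta_m|,\qquad \rho_m=\sup_kt^{-|k-m|}\kappa_k.
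\]
Everything rests on the next statement.

\begin{prop}\label{p.main}
One can assign to each configuration real numbers $\alpha_m,\beta_m$ and series $\varphi_m\in\mA$ with the following properties.
\begin{itemize}
\item[(P1)] \textbf{Smallness}: $|\alpha_m|+|\beta_m|+\|\varphi_m\|\le Ct^{-2}$.
\item[(P2)] \textbf{No backscattering}: for every $\lambda\in\mathbb A$, any sequence with
$U_{m+1}=\lambda e^{\varphi_m(\lambda)}U_m$ solves \eqref{e.rec} at the energy $E(\lambda)$.
\item[(P3)] \textbf{Locality}: the pair $(\alpha_m,\beta_m)$ is a function of $\{(\ell_{m+k},\eta_{m+k})\}_{k\in\Z}$, the function does not depend on $m$, and
\[
|\alpha_m-\tilde\alpha_m|+|\beta_m-\tilde\beta_m|\le Ct^{-1}\rho_m.
\]
\end{itemize}
\end{prop}

The proof is given in Section~\ref{s.prop}. We call the resulting $v$ \emph{the potential of} $\gamma$. It does not depend on how the cells are numbered, and it is translated when $\gamma$ is. It satisfies $|v_n|\le1$ at the wells and $|v_n|\ge t^2/3$ elsewhere.

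Suppose that the $m$-th cells of $\gamma$ and $\tilde\gamma$ occupy the same sites. By \eqref{e.V}, \eqref{e.well}, Lemma~\ref{l.barrier} and (P3), and since $\kappa_{m-1}\le\rho_{m-1}\le t\rho_m$, we have
\begin{equation}\label{e.lip}
|v_{x_m}-\tilde v_{x_m}|\le\rho_m,\qquad |v_n-\tilde v_n|\le Ct^6\rho_m\quad\text{on the $m$-th cell}.
\end{equation}

\section{The Proof of the Main Proposition}\label{s.prop}

We first rewrite (P2) in terms of Laurent coefficients. The element $E(\lambda)\in\mA$ has norm $2t^{-5}\le\frac12$. If $F$ is holomorphic and bounded by $M$ in the unit disc, with real Taylor coefficients, then $F(E(\lambda))$ belongs to $\mA$ and has norm at most $2M$. We may therefore regard $a_m,d_m,s_m$ as elements of $\mA$. By Lemma~\ref{l.barrier}(a), the norms of $d_m$ and $s_m$, and of their first derivatives with respect to the $\eta$'s and $\alpha$'s, are $O(t^{-2})$. Put
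\[
X_m=e^{\alpha_m+d_m+\varphi_m}-1-s_m,\qquad Y_m=e^{\alpha_m+d_m-\varphi_m}-1-s_{m+1}.
\]
Let $\pi_+$ and $\pi_-$ be the projections of $\mA$ onto the modes $j\ge0$ and $j\le0$, respectively. Both keep the constant term.

\begin{lemma}\label{l.modes}
Suppose that, for all $m$,
\begin{equation}\label{e.modes}
\pi_+(X_m+\lambda^{-2}Y_{m-1})=0,\qquad \pi_-(Y_m+\lambda^2X_{m+1})=0.
\end{equation}
Then {\rm(P2)} holds with $\beta_m=-X_m^{(-1)}-Y_{m-1}^{(1)}$.
\end{lemma}

\begin{proof}
After division by $U_m$, the recurrence in (P2) reads
\[
\lambda X_m+\lambda^{-1}Y_{m-1}+\beta_m=0.
\]
The coefficients of $\lambda^j$ on the left vanish for $j\ge1$ by the first equation in \eqref{e.modes}. They vanish for $j\le-1$ by the second equation, taken at $m-1$. The constant term vanishes by the choice of $\beta_m$.
\end{proof}

The unknowns in \eqref{e.modes} are $y_m=(\alpha_m,\varphi_m)\in\R\times\mA$, with norm $|y_m|=|\alpha_m|+\|\varphi_m\|$. Separate the leading parts by writing
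\[
X_m=\alpha_m+\varphi_m+P_m,\qquad Y_m=\alpha_m-\varphi_m+Q_m.
\]
The linear map
\[
\mathcal I(\alpha,\varphi)=\big(\pi_+(\alpha+\varphi),\,\pi_-(\alpha-\varphi)\big)
\]
is a bijection from $\R\times\mA$ onto $\pi_+\mA\times\pi_-\mA$. Indeed, the preimage of $(F_+,F_-)$ is given by $\varphi^{(j)}=F_+^{(j)}$ for $j>0$, by $\varphi^{(j)}=-F_-^{(j)}$ for $j<0$, and by
\[
\alpha=\tfrac12\big(F_+^{(0)}+F_-^{(0)}\big),\qquad \varphi^{(0)}=\tfrac12\big(F_+^{(0)}-F_-^{(0)}\big).
\]
Its norm is at most $\|F_+\|+\|F_-\|$. Thus \eqref{e.modes} is the fixed point equation $y=\Phi(y,\gamma)$, where
\[
\Phi_m(y,\gamma)=-\mathcal I^{-1}\Big(\pi_+P_m+\pi_+(\lambda^{-2}Y_{m-1}),\ \pi_-Q_m+\pi_-(\lambda^2X_{m+1})\Big).
\]
Note that $\Phi_m$ involves only the cells $m-1$, $m$ and $m+1$.

\begin{lemma}\label{l.contract}
There is a $C_1$ such that $\Phi(\cdot,\gamma)$ maps the set $\mathcal Y=\{y:\sup_m|y_m|\le2C_1t^{-2}\}$ into itself. For $y,\tilde y\in\mathcal Y$ and any two configurations,
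\begin{equation}\label{e.contract}
|\Phi_m(y,\gamma)-\Phi_m(\tilde y,\tilde\gamma)|\le C_2t^{-2}\max_{|k-m|\le1}\big(|y_k-\tilde y_k|+\kappa_k\big).
\end{equation}
\end{lemma}

\begin{proof}
The coupling between neighboring cells is small because it moves Laurent coefficients towards $j=0$:
\begin{equation}\label{e.gain}
\|\pi_+(\lambda^{-2}F)\|=\sum_{j\ge0}|F^{(j+2)}|t^j\le t^{-2}\|F\|,\qquad \|\pi_-(\lambda^2F)\|\le t^{-2}\|F\|.
\end{equation}
Suppose that $\sup_m|y_m|\le\delta\le\frac12$. Expanding the exponentials gives
\[
\|P_m\|+\|Q_m\|\le C(\delta^2+t^{-2}),\qquad \|X_m\|+\|Y_m\|\le C.
\]
By \eqref{e.gain}, $|\Phi_m|\le C_1(\delta^2+t^{-2})$. For $\delta=2C_1t^{-2}$ and large $t$, this is at most $\delta$.

Next, let $\partial$ denote a directional derivative in the variables $y$ and $\eta$. Then
\[
\partial P_m=(e^{\alpha_m+d_m+\varphi_m}-1)(\partial\alpha_m+\partial\varphi_m)+e^{\alpha_m+d_m+\varphi_m}\partial d_m-\partial s_m.
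\]
On $\mathcal Y$ the first factor is $O(t^{-2})$, and so are the derivatives of $d_m$ and $s_m$. Hence $P_m$, and likewise $Q_m$, is Lipschitz in $y$ and $\eta$ with constant $O(t^{-2})$. A change of the lengths $\ell_k$ alters $P_m$ and $Q_m$ by $O(t^{-2})$, since both are of that size. It follows that $X_m$ and $Y_m$ are Lipschitz with constant $O(1)$ in $y$, and with constant $O(t^{-2})$ in the configuration. Now \eqref{e.contract} follows from \eqref{e.gain}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.main}]
By Lemma~\ref{l.contract}, $\Phi(\cdot,\gamma)$ is a contraction of the complete metric space $\mathcal Y$. Let $y$ be its fixed point, and define $\beta_m$ as in Lemma~\ref{l.modes}. Then (P1) and (P2) hold. The fixed point is unique, so it commutes with shifts of the index $m$.

Let $y$ and $\tilde y$ be the fixed points for two configurations. Iterating \eqref{e.contract} gives
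\[
|y_m-\tilde y_m|\le\sum_{r\ge1}(C_2t^{-2})^r\max_{|k-m|\le r}\kappa_k\le\sum_{r\ge1}(C_2t^{-1})^r\rho_m\le Ct^{-1}\rho_m.
\]
The series $X_m$ and $Y_{m-1}$ involve only the cells $m-1$ and $m$, so they change by $O(\rho_m)$ in norm. Their coefficients of index $\pm1$, and with them $\beta_m$, therefore change by $O(t^{-1}\rho_m)$. This proves (P3).
\end{proof}

\section{Proof of Delocalization and Localization}\label{s.proofs}

We first show that every configuration produces the band $I$. We then choose the configurations needed for Theorems~\ref{t.main} and~\ref{t.all}, and finally treat the remaining spectrum.

\subsection{The Absolutely Continuous Band}

\begin{prop}\label{p.band}
For the potential of any configuration, the interval $I$ has property {\rm(i)}, and the spectral projection of $H$ onto $[-t^2/4,t^2/4]\setminus I$ vanishes.
\end{prop}

\begin{proof}
For $\lambda\in\mathbb A$, let $U^\lambda$ be the sequence in (P2) with $U^\lambda_0=1$. Let $u^\lambda$ be the corresponding solution of $Hu=E(\lambda)u$. Then $u^{1/\lambda}$ solves the same equation. Put
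\[
w_m(\lambda)=\frac{\lambda e^{\varphi_m(\lambda)}-\lambda^{-1}e^{\varphi_m(1/\lambda)}}{\lambda-\lambda^{-1}}.
\]
The singularities at $\lambda=\pm1$ are removable, and $w_m(1/\lambda)=w_m(\lambda)$. On the boundary of $\mathbb A$ we have $w_m=1+O(t^{-2})$. By the maximum principle the same holds throughout $\mathbb A$. Formula \eqref{e.wr} gives
\begin{equation}\label{e.wr2}
W(u^\lambda,u^{1/\lambda})=\eps(\lambda^{-1}-\lambda)\,a_mw_m\,U^\lambda_mU^{1/\lambda}_m.
\end{equation}
The left-hand side does not depend on $m$. Hence, for all $m\in\Z$ and $\lambda\in\mathbb A$,
\begin{equation}\label{e.product}
U_m^\lambda U_m^{1/\lambda}=\frac{a_0w_0}{a_mw_m}=1+O(t^{-2}).
\end{equation}

If $|\lambda|=1$, then $U_m^{1/\lambda}=\overline{U_m^\lambda}$, because the Laurent coefficients are real. So $|U_m^\lambda|^2=1+O(t^{-2})$. For $\lambda\ne\pm1$ the bounded solutions $u^\lambda$ and $u^{1/\lambda}$ are linearly independent by \eqref{e.wr2}. Thus all solutions are bounded when $E$ lies in the interior of $I$.

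For $m\ge k$, the function
\[
\log\big|U_m^\lambda/U_k^\lambda\big|-\tfrac{m-k}2\log|\lambda|=\tfrac{m-k}2\log|\lambda|+\sum_{j=k}^{m-1}\operatorname{Re}\varphi_j(\lambda)
\]
is harmonic in $t^{-1}<|\lambda|<1$. It is at most $\log2$ on the unit circle, and it is non-positive on $|\lambda|=t^{-1}$ by (P1). Therefore $|U^\lambda_m/U^\lambda_k|\le2|\lambda|^{(m-k)/2}$ in this region. Together with \eqref{e.product}, this shows that $u^\lambda$ decays exponentially at $+\infty$ and $u^{1/\lambda}$ does so at $-\infty$. By \eqref{e.green} and \eqref{e.wr2}, for $t^{-1}<|\lambda|<1$ with $E=E(\lambda)$ non-real,
\[
\int\frac{d\mu_n(x)}{x-E}=\frac{N_n}{\eps(\lambda^{-1}-\lambda)},\qquad N_n=\frac{u^\lambda(n)\,u^{1/\lambda}(n)}{a_0w_0}.
\]

The function $N_n$ is holomorphic in the open annulus and invariant under $\lambda\mapsto1/\lambda$. It is therefore a holomorphic function of $E$ inside the ellipse $E(\partial\mathbb A)$, and it is real on the real axis. The denominator is a branch of $\sqrt{E^2-4\eps^2}$. By Stieltjes inversion, on the interval $|E|<\eps(t+t^{-1})$ we have
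\begin{equation}\label{e.density}
d\mu_n(E)=\frac{N_n(E)\,\chi_I(E)}{\pi\sqrt{4\eps^2-E^2}}\,dE,\qquad\text{where }N_{x_m}=1+O(t^{-2}).
\end{equation}
So $I\subset\sigma(H)$, and the spectrum is purely absolutely continuous on $I$.

It remains to consider real $E$ with $\eps t\le|E|\le t^2/4$, for which $|z|\ge t$. Lemma~\ref{l.barrier}(b) and \eqref{e.rec} give $|U_m|\le\frac12\max(|U_{m-1}|,|U_{m+1}|)$. Iterating, we see that every polynomially bounded solution vanishes. By Theorem~\ref{t.shnol}, these energies carry no spectral weight.
\end{proof}

\subsection{The Choice of Configurations}

We number the cells so that $x_0\le0<x_1$, and use the following \emph{subdivision rule}. Suppose that a set of markers in $\Z$ is unbounded in both directions and has gaps of length at least $6$. We cut a gap of length $N$ into $j$ cells of length $4$ followed by cells of length $3$, where $j\in\{0,1,2\}$ and $j\equiv N\pmod3$.

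\begin{proof}[Proof of Theorem~\ref{t.all}]
(a) By Rokhlin's lemma there is a set $\Omega_0$ of positive measure such that $\Omega_0,T\Omega_0,\dots,T^5\Omega_0$ are disjoint. Use the times $n$ with $T^n\omega\in\Omega_0$ as markers, and apply the subdivision rule. Put $\eta_m=\iota(T^{x_m}\omega)$, where $\iota:\Omega\to[0,1]$ is a Borel injection. The potential of this configuration has the form $v_n=f(T^n\omega)$, where $f=v_0$ is bounded, and measurable by \eqref{e.lip}. From $v$ one recovers the wells as the sites with $|v_n|\le1$. One then recovers $\eta_0$ from $v_{x_0+2}$, and hence $\omega$. Proposition~\ref{p.band} gives (i).

(b) Since there is no fixed point, compactness gives an $N$ such that no $\omega\in\Omega$ contains $N+1$ equal symbols in a row. Color the site $n$ by the word $\omega_n\dots\omega_{n+N-1}$. Neighboring sites then have different colors. Go through the colors in a fixed order, and declare a site of the current color to be a well if neither neighbor is already a well. The wells form a maximal set of pairwise non-adjacent sites, so their gaps are $2$ or $3$. Whether $n$ is a well depends only on a window of bounded size around $n$.

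Put $\eta_m=0$ and $f(\omega)=v_0$. This function is non-constant, since it distinguishes wells from barriers. By \eqref{e.lip}, its oscillation over sequences that agree on $[-r,r]$ is at most a constant times $t^{-r/3}$. Take $t\ge e^{3K}$ and apply Proposition~\ref{p.band}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}, except for {\rm(ii)}]
Let $t=\Lambda^{1/4}$, so that $K=\frac15\log t$. Split the binary digits of $\xi_n$ to obtain two independent uniform variables $\zeta_n$ and $\vartheta_n$. Call $n$ a marker if $\zeta_n>\zeta_k$ for all $k$ with $0<|k-n|\le5$. (Finitary rules of this kind are standard; compare \cite{HSW}.) Distinct markers are at distance at least $6$.

Suppose that there is no marker within distance $5j$ of $n$. Then, almost surely, there is a path of $j$ steps of length at most $5$ that starts at $n$ and along which $\zeta$ increases strictly. The probability of this is at most $10^j/(j+1)!$. In particular the subdivision rule applies almost surely.

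Put $\eta_m=\vartheta_{x_m}$, and let $g(\xi)=v_0$ be the value at $0$ of the potential of this configuration. On the remaining null set put $g=0$. Then $v_n=g(T^n\xi)$. Since only the lengths $3$ and $4$ occur, $|g|\le Ct^3\le\Lambda$. Proposition~\ref{p.band} gives (i).

Let $\mathcal G_r$ be the event that both $[-r+5,-0.9r]$ and $[0.9r,r-5]$ contain a marker. It depends only on $\xi_{-r},\dots,\xi_r$, and its complement has probability at most $Ce^{-cr\log r}$. On $\mathcal G_r$, for large $r$, these variables determine the cells with $|m|\le r/5$ and their parameters $\eta_m$. Let $g_r$ be the conditional expectation of $g$ given $\xi_{-r},\dots,\xi_r$. By \eqref{e.lip}, $|g-g_r|\le Ct^6t^{-r/5}$ on $\mathcal G_r$. This proves the last assertion of the theorem and shows that $g$ has rate $K$.
\end{proof}

\subsection{Proof of Spectral Localization}

We keep the random configuration just defined. The argument is a version of Kotani's spectral averaging trick \cite{K2}. As in \cite{DGK}, we freeze part of the randomness and conclude by Fubini's theorem.

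Let $\mS(v)$ be the set of $E$ with $|E|>t^2/4$ for which at least one of the limits $\lim_{n\to\pm\infty}\frac1{|n|}\log\|A_{n,E}\|$ fails to exist or is zero.

\begin{lemma}\label{l.null}
Almost surely, $\mS(v)$ has Lebesgue measure zero.
\end{lemma}

\begin{proof}
With positive probability, the sites $0,6,\dots,6N$ are markers and $\vartheta_n<1/N$ for $0\le n\le6N$. By ergodicity and \eqref{e.lip}, the potential of the constant configuration $(\ell,\eta)=(3,0)$ is almost surely a right limit of $v$. The same is true for $(\ell,\eta)=(3,1)$.

The barrier values of these two potentials are $\pm t^3+O(t)$ in the first case, and $et^3+O(t)$, $-t^3/e$ in the second. The spectrum of \eqref{e.H} lies within distance $2$ of the values of the potential. So the two spectra do not meet outside $[-3,3]$. By Theorem~\ref{t.kotani}(c), $L(E)>0$ for almost every $E$ with $|E|>3$. For each such $E$, both limits equal $L(E)$ almost surely by Kingman's theorem. Now apply Fubini's theorem.
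\end{proof}

Freeze the variables $\zeta_n$, and with them the cells. The $\eta_m$ are then i.i.d.\ and uniform. We move all of them at once:
\[
\eta_m^\tau=\eta_m+\tau2^{-|m|}.
\]

\begin{lemma}\label{l.line}
Suppose that $\eta^\tau\in[0,1]^\Z$ for $0\le\tau\le\tau_0$, and let $v^\tau$ be the corresponding potentials. Then $S=\mS(v^\tau)$ does not depend on $\tau$. If $S$ is a null set, then $\chi_S(H^\tau)=0$ for almost every $\tau\in[0,\tau_0]$.
\end{lemma}

\begin{proof}
For the configurations at times $\tau$ and $\tau'$ we have $\rho_m\le2^{-|m|}|\tau-\tau'|$. By \eqref{e.lip}, $v^\tau-v^{\tau'}$ decays exponentially, so the first claim follows from Theorem~\ref{t.ruelle}(b). The hypothesis of Lemma~\ref{l.average} holds for the same reason.

By (P3), $|\dot\alpha_m|\le Ct^{-1}2^{-|m|}$. Since $\ell_m\ge3$, formulas \eqref{e.V} and \eqref{e.lip} give, for almost every $\tau$,
\[
\dot v_n\ge\tfrac14t^2\,2^{-|m|}\quad\text{on the $m$-th barrier},\qquad |\dot v_{x_m}|\le2^{-|m|}.
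\]
At a well $x$ we have $(H-v_x)\delta_x=\delta_{x-1}+\delta_{x+1}$, and $|E-v_x|\ge t^2/4-1$ for $E\in S$. Applying $\chi_S(H)$ and taking norms gives
\begin{equation}\label{e.wellweight}
\mu_x(S)\le\mu_{x-1}(S)+\mu_{x+1}(S).
\end{equation}
Each barrier site is adjacent to at most one well, and the weights $2^{-|m|}$ of adjacent cells differ by a factor of $2$. Hence
\[
\sum_n\dot v^\tau_n\mu^\tau_n(S)\ge\Big(\frac{t^2}4-2\Big)\sum_m2^{-|m|}\sum_{x_m<n<x_{m+1}}\mu_n^\tau(S)\ge0.
\]
By Lemma~\ref{l.average}, the left-hand side has integral zero. So, for almost every $\tau$, $\mu_n^\tau(S)=0$ at all barrier sites. By \eqref{e.wellweight} the same holds at the wells.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}\,{\rm(ii)}]
With the cells frozen, let $\mathcal N$ be the Borel set of those $\eta\in[0,1]^\Z$ for which $\mS(v)$ is a null set but $\chi_{\mS(v)}(H)\ne0$. The map $\eta\mapsto\eta^\tau\bmod1$ preserves the product measure. So, for every $\tau_0>0$,
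\[
\Prob(\mathcal N)=\E\,\frac1{\tau_0}\int_0^{\tau_0}\chi_{\mathcal N}(\eta^\tau\bmod1)\,d\tau.
\]
By Lemma~\ref{l.line}, the integral vanishes unless $\eta_m\ge1-\tau_02^{-|m|}$ for some $m$. That event has probability at most $3\tau_0$. Letting $\tau_0\to0$ gives $\Prob(\mathcal N)=0$. By Fubini's theorem and Lemma~\ref{l.null}, $\chi_{\mS(v)}(H)=0$ almost surely.

If $|E|>t^2/4$ and $E\notin\mS(v)$, then by Theorem~\ref{t.ruelle}(a) every polynomially bounded solution decays exponentially in both directions. Theorem~\ref{t.shnol} and Proposition~\ref{p.band} now show that the spectrum outside $I$ is pure point, with exponentially decaying eigenfunctions. It is non-empty because $\|H\|\ge\sup_n|v_n|\ge t^2/3$.
\end{proof}

\section{Faster Rates: An Obstruction}\label{s.fast}

In this section we prove Theorem~\ref{t.fast}. The idea is that, at a faster rate, the relation expressing the absence of reflection continues analytically to a disc containing the whole spectrum. The matrices $B^\pm_n$ below are the holonomies familiar from \cite{BGV,ADZ1}.

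\begin{proof}[Proof of Theorem~\ref{t.fast}]
Suppose that $\mZ$ has positive measure. Let $\xi'$ be obtained from $\xi$ by resampling $\xi_0$. Primes will refer to the corresponding potential $v'$. Put $e_n=v_n'-v_n$ and $b=2\Lambda+4$. Comparing $g$ with $g_{|n|-1}$ gives $\E|e_n|\le Ce^{-K|n|}$. Thus, almost surely,
\begin{equation}\label{e.sum}
\sum_n|e_n|\,b^{2|n|}<\infty.
\end{equation}
By the Efron--Stein inequality, $\frac12\sum_n\E e_n^2\ge\operatorname{Var}g>0$. So $e\not\equiv0$ with positive probability.

By the ergodic theorem, almost surely $\sup_n|v_{n+k}-v_n|\ge\E|v_k-v_0|$ for all $k$. By mixing, the right-hand side has a positive limit as $k\to\infty$. So $v$ is almost surely not almost periodic. Fix a sample for which this is the case, $e\not\equiv0$, \eqref{e.sum} holds, and the conclusions of Theorem~\ref{t.kotani} hold for both $H$ and $H'$.

Let $\mathbb D=\{|E|<\Lambda+3\}$. On this disc all one-step transfer matrices and their inverses have norm at most $b$. Omitting the energy from the notation, define
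\begin{align*}
B_n^+&=\lim_{N\to+\infty}(\Pi'_N\cdots\Pi'_{n+1})^{-1}\,\Pi_N\cdots\Pi_{n+1},\\
B_n^-&=\lim_{N\to-\infty}\Pi'_n\cdots\Pi'_N\,(\Pi_n\cdots\Pi_N)^{-1}.
\end{align*}
Consecutive approximants differ by at most $|e_N|b^{2|N-n|}$. By \eqref{e.sum}, the limits are uniform on $\mathbb D$, and $B_n^\pm\to\mathrm{Id}$ as $n\to\pm\infty$. The matrices $B_n^\pm$ are holomorphic, are real on the real axis, have determinant $1$, and satisfy
\begin{equation}\label{e.intertwine}
B_n^\pm\,\Pi_n=\Pi_n'\,B_{n-1}^\pm.
\end{equation}
Consequently $B_n^\pm\vec u_\pm(n)$ is a solution for $H'$ that is square summable at $\pm\infty$. In terms of M\"obius transformations, $m'_\pm=B_0^\pm\cdot m_\pm$.

Put $M=(B_0^-)^{-1}B_0^+$. Both operators are reflectionless on $\mZ$. So for almost every $E\in\mZ$ the boundary values satisfy
\[
B_0^+\cdot m_+=m'_+=\overline{m'_-}=B_0^-\cdot\overline{m_-}=B_0^-\cdot m_+.
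\]
The real matrix $M(E)$ therefore fixes $m_+$, and also $m_-=\overline{m_+}$. By the Luzin--Privalov uniqueness theorem and conjugation symmetry,
\begin{equation}\label{e.quadratic}
M_{21}m_\pm^2+(M_{22}-M_{11})m_\pm-M_{12}=0\qquad\text{on }\mathbb D\setminus\R.
\end{equation}
Recall that $m_+\ne m_-$ off the real axis. There are two cases.

\smallskip
\emph{Case 1: $M_{21}\not\equiv0$.} By \eqref{e.quadratic}, $m_++m_-$ and $m_+m_-$ extend meromorphically to $\mathbb D$. They are also holomorphic off $[-\Lambda-2,\Lambda+2]$, with at most a pole at infinity. Hence they are real rational functions, and so is $D=(m_+-m_-)^2$.

Away from finitely many real points, $m_\pm$ therefore continue analytically across $\R$ from above. Their values on $\R$ are real and distinct where $D>0$, and they are non-real and conjugate where $D<0$. By \eqref{e.green}, the Borel transforms of $\mu_0$ and $\mu_1$ are $1/(m_+-m_-)$ and $m_+m_-/(m_+-m_-)$. Thus $\sigma(H)$ coincides with $\{D<0\}$ up to a finite set, and $H$ is reflectionless there. Since $\sigma(H)$ has no isolated points, Theorem~\ref{t.gap} shows that $v$ is almost periodic. This is a contradiction.

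\smallskip
\emph{Case 2: $M_{21}\equiv0$.} Now \eqref{e.quadratic} is a linear equation with two distinct roots, so $M=\pm\mathrm{Id}$. By \eqref{e.intertwine}, $B_n^+=\pm B_n^-$ for all $n$. We claim that $B_n^+$ extends to a bounded entire function.

Let $|E|>\Lambda+\frac52$, where $u_\pm$ are still defined, and put
\[
r_k^+=\frac{u_+(k+1)}{u_+(k)},\qquad r_k^-=\frac{u_-(k)}{u_-(k+1)}.
\]
Then $r_k^+=(E-v_{k+1}-r^+_{k+1})^{-1}$. These maps preserve the disc $|r|\le\frac12$ and contract it by a factor of $\frac14$. So $r_k^+$ is holomorphic in $E$, and $|r^+_k|\le(|E|-\Lambda-\frac12)^{-1}\le\frac12$. Moreover, with $\delta r_k=r_k'^+-r_k^+$,
\[
|\delta r_k|\le\tfrac14\big(|e_{k+1}|+|\delta r_{k+1}|\big),\qquad
\frac{r_k^+}{r_k'^+}-1=-r_k^+\big(e_{k+1}+\delta r_{k+1}\big).
\]
It follows that $\sum_k|\delta r_k|\le\sum_k|e_k|$, and that the product $c_n^+=\prod_{k\ge n}r_k^+/r_k'^+$ converges to a holomorphic function that tends to $1$ as $E\to\infty$.

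If in addition $E\in\mathbb D$, normalize $u'_+$ by $\vec u\,'_+(k)=B_k^+\vec u_+(k)$. Since $B_k^+\to\mathrm{Id}$, we have $u'_+(k)/u_+(k)\to1$ as $k\to+\infty$. Therefore $u'_+(n)/u_+(n)=c_n^+$. The same argument at $-\infty$ gives a function $c_n^-$ with the same properties and with $u'_-(n+1)/u_-(n+1)=c_n^-$. Hence, on the annulus $\Lambda+\frac52<|E|<\Lambda+3$,
\[
B_n^+=\begin{pmatrix}r_n'^+&1\\1&r_n'^-\end{pmatrix}
\begin{pmatrix}c_n^+&0\\0&\pm c_n^-\end{pmatrix}
\begin{pmatrix}r_n^+&1\\1&r_n^-\end{pmatrix}^{-1}.
\]
The right-hand side is holomorphic for $|E|>\Lambda+\frac52$ and tends to $\diag(\pm1,1)$ at infinity. This proves the claim. By Liouville's theorem and $\det B_n^+=1$, we get $B_n^+=\mathrm{Id}$ for every $n$. Then \eqref{e.intertwine} gives $v'=v$, which is again a contradiction.

\smallskip
So $\mZ$ is a null set, and Theorem~\ref{t.kotani}(a) completes the proof.
\end{proof}

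\end{document}
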